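\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{subsection}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\e}{\epsilon}

\begin{document}

\title{Long-time existence for radial pulsations of gaseous stars}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that radial pulsations of size $\e$ of a self-gravitating ideal gas surrounded by vacuum stay regular and small during a time $\e^{-A}$, for every $A$ and almost every adiabatic exponent $\gamma>4/3$. The equilibrium is any smooth one whose density vanishes to integer order at the surface, for instance Eddington's standard model. We use a normal form below a frequency cut-off and a corrected Sobolev energy. The difficulty is that the equation is quasi-linear, degenerates at the vacuum boundary, and has frequencies which are not explicit and are asymptotically equally spaced.
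\end{abstract}

\addtocounter{section}{-1}
\section{Introduction}

Consider a ball of ideal gas held together by its own gravity and surrounded by vacuum. Its adiabatic motions obey the Euler--Poisson system
\[
\begin{gathered}
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad
\rho(\partial_t+u\cdot\nabla)u+\nabla p=-\rho\nabla\Phi,\\
(\partial_t+u\cdot\nabla)(p\rho^{-\gamma})=0,\qquad \Delta\Phi=4\pi\rho,
\end{gathered}
\]
with $p=0$ on a free boundary which moves with the gas. We study the lifespan of radial solutions issued from a smooth perturbation of size $\e$ of an equilibrium. This is the classical model of stellar pulsation (Eddington \cite{Ed}, Ledoux and Walraven \cite{LW}). For $\gamma>4/3$ the linearized motion is a superposition of undamped oscillations; see Beyer \cite{Be}.

The mathematical theory of the nonlinear problem has mostly dealt with the isentropic case. Local existence with a physical vacuum boundary is due to Coutand and Shkoller \cite{CS} and Jang and Masmoudi \cite{JM}, and to Luo, Xin and Zeng \cite{LXZ1} for radial motions with gravity. Lane--Emden stars are unstable when $6/5<\gamma<4/3$ (Jang \cite{J1}). For $\gamma>4/3$ their variational stability (Rein \cite{Re}) holds as long as a solution exists, and does not control its regularity. Global regular solutions are known when viscosity \cite{LXZ2} or expansion \cite{HJ} provides decay. Near a static inviscid star, the closest results are those of Makino \cite{Ma} and Jang \cite{J2}. They construct solutions which follow one linear mode during a time that tends to infinity as $\e\to0$. Energy estimates alone stop at times of order $\e^{-1}$, and we know of no result beyond that scale.

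The scale $\e^{-1}$ is a real barrier. For a uniform gas with periodic data it is the time at which shocks form (Lax \cite{La}). In a star the frequencies are still equally spaced up to an error $O(1/j)$, and nothing decays. The question is whether this weak dispersion is enough to delay the shocks. That stratification can prevent shocks has been stressed by Temple and Young \cite{TY}, for special time-periodic solutions in one dimension.

We show that it delays them beyond every power of $\e^{-1}$, for all small smooth radial displacements and velocities, and for all $\gamma>4/3$ outside a set of Hausdorff dimension zero. The result covers the Lane--Emden profiles of index $0,1,2,3,4$. As is usual in pulsation theory, the adiabatic exponent is a parameter independent of the profile. The theorem therefore does not decide any prescribed value of $\gamma$, in particular not the isentropic one. It does not treat non-integer indices or non-radial motions.

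Our starting point is the method used by Zhang \cite{Z} for the Klein--Gordon equation with quadratic potential, following Delort \cite{D1}. A normal form is performed only at frequencies below $\e^{-\theta}$, where small divisors which lose powers of the frequency cost only a power of $\e$. Above the cut-off one relies on a cancellation of the leading term in the derivative of the Sobolev energy. In \cite{Z,D1} this gains a fixed power of $\e$. For semi-linear equations, Bernier, Faou and Gr\'ebert \cite{BFG} and Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI} reached all powers, by observing that the total action of the high modes is almost conserved and by interpolating. We follow that strategy. Quasi-linear almost global results are known for Klein--Gordon equations on spheres (Delort \cite{D2}) and for one-dimensional capillary waves (Berti and Delort \cite{BD}). They use explicit frequencies and do not allow the degeneracy met here.

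Three points require new arguments. We bound the small divisors of a spectrum which is not explicit. We define the action of the high modes through a Hilbert transform in time, which avoids any normal form at high frequency. Finally we restore the cancellation in the Sobolev energy by a weight transported along the sound rays, a variant of the reduction to constant coefficients in \cite{BD}. Our normal form is a Lindstedt series, related to the modulated Fourier expansions of \cite{CHL}. The idea of viewing the vacuum boundary as the origin of a higher-dimensional space is taken from \cite{Ma}.

\section{The equation of radial pulsations}

\subsection{Lagrangian formulation and Sobolev spaces}

We normalize the radius of the equilibrium to $1$ and write $s=r^2$.

\begin{defn}
A density $\rho_0$ is admissible if $\rho_0=(1-s)^\alpha\tilde\rho(s)$, where $\alpha\ge0$ is an integer and $\tilde\rho$ is smooth and positive on $[0,1]$.
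\end{defn}

For such a density set
\[
g(r)=4\pi\int_0^1\rho_0(\tau r)\tau^2d\tau,\qquad p_0(r)=\int_r^1\rho_0\,g\,r'dr',\qquad \Theta=\frac{p_0}{\rho_0}.
\]
The mass inside the radius $r$ is $r^3g$, so $(\rho_0,p_0)$ is an equilibrium for every $\gamma$. Both $g$ and $\Theta/(1-s)$ are smooth positive functions of $s\in[0,1]$. The Lane--Emden function of integer index $\alpha\le4$ is analytic in $r^2$ up to and across its first zero, which is simple. Its $\alpha$-th power is thus admissible after scaling. Eddington's standard model is the case $\alpha=3$.

Let the shell which rests at radius $r$ move to $r(1+y(t,r))$, keeping its mass and its entropy. Then $\rho=\rho_0/J$ and $p=p_0J^{-\gamma}$, with $J=(1+y)^2(1+y+2sy_s)$. Put $a_0=\frac2\pi\int_0^1\Theta^{-1/2}dr$ and take $a_0/\sqrt\gamma$ as unit of time. Newton's law becomes
\begin{equation}\label{eq}
y_{tt}+F(y)=0,\qquad
F(y)=\frac{a_0^2}{\gamma}\Big\{(1+y)^2\big[2\Theta\,\partial_s(J^{-\gamma})-gJ^{-\gamma}\big]+\frac{g}{(1+y)^2}\Big\}.
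\end{equation}
No boundary condition other than regularity is imposed.

Introduce the acoustic variable $x=a_0^{-1}\int_0^r\Theta^{-1/2}dr'\in[0,\pi/2]$. If $r=\sin\theta$, then $dx/d\theta$ is a smooth positive function of $s$. Hence $s\mapsto\sin^2x$ is a diffeomorphism of $[0,1]$, and smooth functions of $s$ are the same as smooth even functions of $x\in\T=\R/\pi\Z$. Moreover $\rho_0r^4dr=a_0w\,dx$, where
\[
w=\rho_0r^4\Theta^{1/2}=w_0e^{2\phi},\qquad w_0=\sin^4x\,|\cos x|^{2\alpha+1},
\]
and $\phi$ is smooth and even on $\T$.

Let $\Sp$ be the unit sphere of $\R^5\times\R^{2\alpha+2}$. Its dimension is $d=2\alpha+6$. We regard functions of $x$ as functions on $\Sp$ invariant under $O(5)\times O(2\alpha+2)$, with $\sin x$ the length of the first component. The volume is then a multiple of $w_0dx$, and from now on $\Delta=w_0^{-1}\partial_xw_0\partial_x$ denotes the Laplacian of $\Sp$. We write $H^n$ for the space of invariant functions in $H^n(\Sp)$, and $X^n=H^n\times H^{n-1}$. The bracket $\langle u,v\rangle=\int_0^{\pi/2}uv\,w\,dx$ is bilinear, also for complex functions.

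\begin{lem}\label{ds}
For every $n\ge0$, $\partial_s$ is bounded from $H^{n+2}$ to $H^n$.
\end{lem}

\begin{proof}
We may replace $s$ by $\varsigma=\sin^2x$. In this variable
$\Delta=4\varsigma^{-3/2}(1-\varsigma)^{-\alpha}\partial_\varsigma\,\varsigma^{5/2}(1-\varsigma)^{\alpha+1}\partial_\varsigma$. So for smooth $v$
\[
4(1-\varsigma)^{\alpha+1}v_\varsigma=\int_0^1\tau^{3/2}(1-\tau\varsigma)^\alpha(\Delta v)(\tau\varsigma)\,d\tau .
\]
On $\{\varsigma\le2/3\}$ the $H^n$ norm is equivalent to that of radial functions on a ball of $\R^5$. There the dilation $\varsigma\mapsto\tau\varsigma$ has norm at most $C\tau^{-5/4}$, and the integral converges. On $\{\varsigma\ge1/3\}$ we integrate from $\varsigma=1$ and work in $\R^{2\alpha+2}$. The factors are then $\tau^\alpha$ and $\tau^{-(\alpha+1)/2}$, whose product is again integrable.
\end{proof}

In particular $C^n([0,1])\subset H^n$ and $H^{2n+d}\subset C^n([0,1])$, in the variable $s$.

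\begin{lem}\label{struct}
One has $F(y)=f(x,y,y_s,\Delta y)$, where $f$ is smooth on $\Sp$ and holomorphic near $0$ in its last three arguments. The derivative of $F$ is
\begin{equation}\label{lin}
F'(y)v=-w^{-1}\partial_x(wc^2v_x)+bv,\qquad c=c(y)=(1+y)^2J^{-(\gamma+1)/2},
\end{equation}
where $b=F'(y)1$ has the same form as $F(y)$. In particular
\[
\cL:=F'(0)=\cL_0+\mu g_0,\qquad \cL_0=-w^{-1}\partial_xw\partial_x,\quad g_0=a_0^2g,\quad \mu=3-\frac4\gamma .
\]
\end{lem}

\begin{proof}
In (\ref{eq}) the second derivative occurs only through $s\Theta y_{ss}$, which is a combination of $\Delta y$ and $y_s$ with smooth coefficients. Next, $\gamma a_0^{-2}F$ is the gradient in $L^2(\rho_0r^4dr)$ of
\[
\int_0^1\Big(\frac{p_0J^{1-\gamma}}{\gamma-1}\,r^2-\frac{\rho_0\,g\,r^4}{1+y}\Big)dr,
\]
because the variation of $J$ is $r^{-2}\partial_r(r^3(1+y)^2v)$. Thus $F'(y)$ is a second order operator, symmetric for $\langle\cdot,\cdot\rangle$. Such an operator is determined by its leading coefficient and its value on constants, and these are read from (\ref{eq}).
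\end{proof}

The condition $\gamma>4/3$ means $\mu\in(0,3)$, and then $\cL$ is a positive elliptic operator on $\Sp$. Its invariant eigenvalues are simple, since the eigenvalue equation has only a one-dimensional space of solutions smooth at $x=0$. We denote them by $\omega_1^2<\omega_2^2<\cdots$, with $\omega_j>0$ and real orthonormal eigenfunctions $e_j$. We equip $H^n$ with the norm $\|v\|_n=\|\cL^{n/2}v\|_{L^2(w\,dx)}$.

\subsection{Statement of main theorem}

Let $I_j(t)=\langle y_t,e_j\rangle^2+\omega_j^2\langle y,e_j\rangle^2$ be the energy of the $j$-th mode.

\begin{thm}\label{main}
Let $\rho_0$ be admissible. There is a set $\mathcal N\subset(4/3,\infty)$ of Hausdorff dimension zero with the following property. Let $\gamma\in(4/3,\infty)\setminus\mathcal N$, and let $A\ge1$ and $k\ge d+12$ be integers. Then there are an integer $m$ and $\e_0,C>0$ such that, for $0<\e<\e_0$ and all real data $U_0$ with $\|U_0\|_{X^m}\le\e$, equation (\ref{eq}) has a unique solution with
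\[
(y,y_t)\in C^0([-\e^{-A},\e^{-A}],X^{k+1}),\qquad (y,y_t)|_{t=0}=U_0 .
\]
On this interval
\[
\|(y,y_t)\|_{X^{k+1}}\le C\e,\qquad \sum_j|I_j(t)-I_j(0)|\le C\e^{5/2},
\]
and $(y,y_t)$ stays within $\e^A$ of a quasi-periodic function of $t$ in $X^{k+1}$.
\end{thm}

In particular $J=1+O(\e)$. No shock forms, and the squared sound speed $\gamma\Theta J^{1-\gamma}$ continues to vanish to first order at the surface. The proof uses the condition $\gamma\notin\mathcal N$ only through inequality (\ref{NR}) below.

\subsection{A property of the spectrum}

The invariant eigenvalues of $-\Delta$ are $\Lambda_j=(2j-2)(2j+d-3)$, $j\ge1$. We set $\zeta_j=1/\Lambda_j$ for $j\ge2$. The operator $\cL_0$ does not depend on $\gamma$, so $\omega_j$ is a function of $\mu$ alone.

\begin{pro}\label{asym}
Let $I\subset(0,3)$ be a compact interval. Then $\omega_j=2j+O(1)$ and $|\partial_\mu^n\omega_j|\le C_n/j$ on $I$, for every $n\ge1$. There is a function $\Psi(v,\zeta)$, smooth near $(0,0)$, such that for $n\ge1$, uniformly on $I$,
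\begin{equation}\label{exp}
\partial_\mu^n\omega_j=\zeta_j^{\,n-1/2}(\partial_v^n\Psi)(\mu\zeta_j,\zeta_j)+O(j^{-\infty}).
\end{equation}
Moreover $\partial_v^n\Psi(0,0)\ne0$ for infinitely many $n$.
\end{pro}

\begin{proof}
Conjugation by $e^\phi$ turns $\cL$ into $-\Delta$ plus a bounded potential, and $\Lambda_{j+1}-\Lambda_j\to\infty$. So for large $j$, $\omega_j^2$ is holomorphic in $|\mu|<4$ and equals $\Lambda_j+O(1)$ there. The first assertions follow from Cauchy's inequalities.

\emph{Step 1.} Let $q$ be a smooth real even function on $\T$, depending smoothly on a parameter $u$. We claim that the $j$-th invariant eigenvalue of $-\Delta+q$ is
\begin{equation}\label{quasi}
\Lambda_j+\kappa(u,\zeta_j)+O(j^{-\infty}),
\end{equation}
locally uniformly in $u$, for some smooth $\kappa$. We use an ansatz in the style of Olver \cite[Chapter 12]{Ol}. Let $-\Delta\pi_j=\Lambda_j\pi_j$ with $\pi_j$ normalized, and let $h_0=w_0'/w_0$. For $\mathsf A$ even and $\mathsf B$ odd on $\T$,
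\begin{align*}
(\Delta+\Lambda_j+\kappa-q)(\mathsf A\pi_j+\mathsf B\pi_j')
={}&\big[\mathsf A''+h_0\mathsf A'+(\kappa-q)\mathsf A-2\Lambda_j\mathsf B'\big]\pi_j\\
&+\big[2\mathsf A'+\mathsf B''-(h_0\mathsf B)'+(\kappa-q)\mathsf B\big]\pi_j' .
\end{align*}
The function $h_0$ is odd with simple poles at $0$ and $\pi/2$, so it maps smooth odd functions to smooth even ones. Insert the formal series
\[
\mathsf A=1+\sum_{n\ge1}\mathsf A_n\zeta_j^n,\qquad \mathsf B=\sum_{n\ge1}\mathsf B_n\zeta_j^n,\qquad \kappa=\sum_{n\ge0}\kappa_n\zeta_j^n .
\]
The first bracket vanishes at order $n$ if $2\mathsf B_{n+1}'-\kappa_n$ equals a known even function. This fixes $\kappa_n$ and an odd periodic $\mathsf B_{n+1}$. The second bracket vanishes at order $n+1$ if $\mathsf A_{n+1}'$ equals a known odd function, which has an even periodic primitive. Since $\|\pi_j'\|_{L^2}=O(j)$, the truncated series give quasi-modes of norm $1+o(1)$ and of arbitrary accuracy. The only eigenvalue at bounded distance from $\Lambda_j$ is the $j$-th one. Borel's lemma now gives (\ref{quasi}).

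\emph{Step 2.} For small real $u$, let $L(u)$ be the mean of $\sqrt{1-ug_0}$ over $\T$. Use the variable $\tilde x=L(u)^{-1}\int_0^x\sqrt{1-ug_0}$. In this variable $(1-ug_0)^{-1}\cL_0$ equals $L(u)^{-2}$ times an operator of the same form as $\cL_0$, with weight $w\sqrt{1-ug_0}$. It is therefore conjugate to $L(u)^{-2}(-\Delta+q)$, with $q$ as in Step 1.

Now $\cL e_j=\omega_j^2e_j$ says that $\omega_j^2$ is an eigenvalue of $(1-ug_0)^{-1}\cL_0$ for $u=\mu/\omega_j^2$. For large $j$ it is the $j$-th one, because $u=O(j^{-2})$ and $\omega_j^2=\Lambda_j+O(1)$. By (\ref{quasi}), the number $\zeta_j^{1/2}\omega_j$ solves up to $O(j^{-\infty})$ the equation
\[
\Psi^2L(v/\Psi^2)^2=1+\zeta\,\kappa(v/\Psi^2,\zeta),\qquad\text{at } (v,\zeta)=(\mu\zeta_j,\zeta_j).
\]
The implicit function theorem gives a smooth solution $\Psi(v,\zeta)$ with $\Psi(0,0)=1$, and
$\omega_j-\zeta_j^{-1/2}\Psi(\mu\zeta_j,\zeta_j)=O(j^{-\infty})$. All $\mu$-derivatives of this difference are bounded, so by interpolation they are $O(j^{-\infty})$ too. This is (\ref{exp}).

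\emph{Step 3.} The function $\Psi_0=\Psi(\cdot,0)$ is analytic, and $\sqrt{\Psi_0(v)^2-vg_0}$ has mean $1$ over $\T$. If $\Psi_0$ were a polynomial, this identity would extend analytically to all $v<0$. That is impossible, since the mean is at least $\sqrt{|v|\min g_0}$.
\end{proof}

\section{Long time existence}

\subsection{Properties of the nonlinear operator}

Let $F_l$ be the symmetric $l$-linear term of the Taylor series of $F$. By Lemmas \ref{ds} and \ref{struct} and the tame product estimate on $\Sp$,
\begin{equation}\label{tame}
\|F_l(v_1,\dots,v_l)\|_n\le C_{n,l}\sum_i\|v_i\|_{n+2}\prod_{i'\ne i}\|v_{i'}\|_d .
\end{equation}

For a function of time we set, at each fixed time,
\[
|v|_n=\sum_{j\le n}\|\partial_t^jv\|_{n-j}.
\]
If $n>d/2$, the jets $(\partial_t^jv)_{j\le n}$ with this norm form a Banach algebra under the Leibniz product. This follows from the inclusion $H^{n-i}\cdot H^{n-j}\subset H^{n-i-j}$ for $i+j\le n$. So for $n\ge d$, $F$ is analytic near $0$ from the norm $|\cdot|_n$ to the norm $|\cdot|_{n-2}$, and so are $c$ and $b$.

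\begin{lem}\label{equiv}
Let $n\ge d$. There is $\delta>0$ such that the following holds. If $|y|_n,|\tilde y|_n\le\delta$ and $V=y-\tilde y$ satisfies $V_{tt}+F(y)-F(\tilde y)=-E$, then the three quantities
\[
|V|_n,\qquad \|(V,V_t)\|_{X^n},\qquad \|(\partial_t^{n-1}V,\partial_t^nV)\|_{X^1}
\]
are equivalent, up to an additive error $C|E|_{n-2}$.
\end{lem}

\begin{proof}
The map $F-\cL$ vanishes to second order at $0$. So for $j\le n-2$,
\[
\|\partial_t^{j+2}V+\cL\partial_t^jV\|_{n-j-2}\le C\delta|V|_n+|E|_{n-2}.
\]
Use this for increasing or for decreasing $j$, and absorb the term $C\delta|V|_n$.
\end{proof}

For a solution of (\ref{eq}), induction on $j$ also shows that $|y|_n\le C\|(y,y_t)\|_{X^n}$ as soon as the right hand side is small.

\begin{lem}\label{faa}
Let $n\ge d+10$. Then
\[
\partial_t^nF(y)=F'(y)\partial_t^ny+n\big(\partial_tF'(y)\big)\partial_t^{n-1}y+\Gamma_n(y),
\]
where $\Gamma_n(0)=0$ and $\|\Gamma_n(y)-\Gamma_n(\tilde y)\|_0\le C|y-\tilde y|_n$ when $|y|_n$ and $|\tilde y|_n$ are small.
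\end{lem}

\begin{proof}
Let $u=(y,y_s,\Delta y)$, so that $|u|_{n-2}\le C|y|_n$. Each term of $\Gamma_n$ is a derivative of $f$ times a product of factors $\partial_t^{j_i}u$, with $j_i\le n-2$ and $\sum j_i=n$. We estimate the factor of highest order in $L^2$. The others have $j_i\le n/2$ and are bounded in $L^\infty$ by Sobolev's embedding.
\end{proof}

\begin{pro}\label{local}
Let $k\ge d+12$. Data which are small enough in $X^{k+1}$ give rise to a unique solution of (\ref{eq}) on $[-1,1]$, continuous for the norm $|\cdot|_{k+1}$.
\end{pro}

\begin{proof}
Let $\Pi_K$ be the projector on $e_1,\dots,e_K$, and solve $y_{tt}+\Pi_KF(y)=0$ with projected data. Lemma \ref{equiv} holds for this equation, uniformly in $K$. By Lemma \ref{faa}, $W=\partial_t^ky$ satisfies
\[
\|W_{tt}+\Pi_KF'(y)W\|_0\le C|y|_{k+1}
\]
while $|y|_{k+1}$ is small. The energy $\|W_t\|_0^2+\langle F'(y)W,W\rangle$ is equivalent to $|y|_{k+1}^2$, and its derivative is $O(|y|_{k+1}^2)$. This gives a bound on $[-1,1]$ independent of $K$, and a solution by compactness.

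In the limit, $W$ solves a linear wave equation on $\Sp$ with $C^2$ principal coefficients and a source in $L^\infty_tH^0$. Hence $(W,W_t)$ is continuous in $X^1$. Lemma \ref{equiv}, applied to $y$ and its time translates, gives continuity in $|\cdot|_{k+1}$. Finally the difference $V$ of two solutions satisfies $V_{tt}+\int_0^1F'(\tilde y+\tau V)d\tau\,V=0$. The energy inequality for this equation gives uniqueness.
\end{proof}

\subsection{Small divisor bounds}

\begin{thm}\label{small}
There is a set $\mathcal N\subset(4/3,\infty)$ of Hausdorff dimension zero such that, for $\gamma\notin\mathcal N$ and every $R$, there are $c_0,\tau>0$ with
\begin{equation}\label{NR}
\operatorname{dist}\Big(\sum_{j\le N}\ell_j\omega_j,\Z\Big)\ge c_0N^{-\tau}
\qquad\text{for all } N\ge1,\ \ell\in\Z^N,\ 0<\sum|\ell_j|\le R .
\end{equation}
\end{thm}

Fix $R$ and a compact interval $I\subset(0,3)$. We consider the functions $\Xi(\mu)=\sum_{l=1}^\nu\ell_l\,\omega_{j_l}(\mu)$, where $j_1<\dots<j_\nu$, the $\ell_l$ are nonzero integers, and $\sum|\ell_l|\le R$.

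\begin{lem}\label{nondeg}
There are $K,c_0,\tau$ such that $\max_{1\le n\le K}|\Xi^{(n)}(\mu)|\ge c_0j_\nu^{-\tau}$ for all such $\Xi$ and all $\mu\in I$.
\end{lem}

\begin{proof}
First, no $\Xi$ is constant. Indeed the simple eigenvalue $\omega_j^2$ is analytic in $\mu\in\R$, with derivative $\langle g_0e_j,e_j\rangle\ge\min g_0>0$. It vanishes at exactly one point $\mu_j$, and $0=\mu_1>\mu_2>\cdots$. So $\Xi$ is analytic on $(\mu_{j_1},\infty)$, and $|\Xi'|\to\infty$ as $\mu\downarrow\mu_{j_1}$. By compactness, the conclusion of the lemma holds for any finite family of functions $\Xi$.

We now argue by induction on $\nu$. Let $K,c_0,\tau$ be valid for fewer than $\nu$ terms. Suppose that $j_{l+1}\ge C_1j_l^{\tau}$ for some $l<\nu$, with $C_1$ large. Since $|\partial_\mu^n\omega_j|\le C_n/j$, the first $l$ terms dominate the others, and we are done. In the remaining case, which includes $\nu=1$, we have $j_\nu\le Cj_1^{B}$ for some fixed $B$. After discarding a finite family we may assume that $j_1$ is large.

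Choose $n_1>\dots>n_\nu\ge1$ with $\partial_v^{n_i}\Psi(0,0)\ne0$, and write $\xi_l=\zeta_{j_l}$, so that $\xi_1>\dots>\xi_\nu$. By (\ref{exp}) and Taylor's formula, for any $K'$,
\[
\det\big(\partial_\mu^{n_i}\omega_{j_l}\big)=\prod_l\xi_l^{-1/2}\,\det\big(\xi_l^{n_i}u_i(\xi_l)\big)+O(j_1^{-K'}).
\]
Here the $u_i$ are polynomials with bounded coefficients, and $u_i(0)=\partial_v^{n_i}\Psi(0,0)$. Expand the determinant on the right by multilinearity. For $m_1>\dots>m_\nu$, $\det(\xi_l^{m_i})$ is the Vandermonde determinant of the $\xi_l$ times a Schur polynomial. That polynomial has nonnegative coefficients and is comparable to its leading monomial $\prod\xi_l^{m_l-\nu+l}$.

In each nonzero term of the expansion, the ordered exponents satisfy $m_l\ge n_l$. Some inequality is strict, except in the term $\prod u_i(0)\det(\xi_l^{n_i})$. The other terms are therefore smaller than this one by a factor $O(\xi_1)$. Since $|\xi_l-\xi_{l'}|\ge j_\nu^{-3}/C$ for $l\neq l'$, we get for large $j_1$
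\[
\big|\det\big(\partial_\mu^{n_i}\omega_{j_l}\big)\big|\ge C^{-1}j_\nu^{-\tau'}-Cj_1^{-K'},
\]
with $\tau'$ depending only on the $n_i$. Take $K'>B\tau'$. The entries of the matrix are bounded, so Cramer's rule gives $\max_i|\Xi^{(n_i)}|\ge j_\nu^{-\tau'}/C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Let $N=j_\nu$. The derivatives of $\Xi$ of orders $1$ to $K+1$ are bounded on $I$. So we can cut $I$ into $O(N^\tau)$ intervals, on each of which one derivative of order between $1$ and $K$ has modulus at least $c_0N^{-\tau}/2$. On such an interval $\Xi$ has at most $K$ monotone pieces, and it comes within distance $1$ of a bounded number of integers. By the standard sublevel estimate, for $\tau_1>\tau$, the set
\[
\{\mu\in I:\operatorname{dist}(\Xi,\Z)<N^{-\tau_1}\}
\]
is covered by $O(N^\tau)$ intervals of length $O(N^{(\tau-\tau_1)/K})$. There are $O(N^R)$ functions $\Xi$ with $j_\nu=N$.

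Given $\delta>0$, choose $\tau_1$ so large that the $\delta$-th powers of all these lengths have a finite sum. Then the points lying in infinitely many of the above sets have $\delta$-dimensional Hausdorff measure zero. The points where some $\Xi$ is an integer are countable. At every other point of $I$, (\ref{NR}) holds with exponent $\tau_1$. So the set where (\ref{NR}) fails for all $c_0,\tau$ has dimension at most $\delta$, for every $\delta$. We take the union over $R$ and over a sequence of intervals exhausting $(0,3)$.
\end{proof}

\subsection{Normal form and rewriting of the equation}

From now on we fix $\gamma\notin\mathcal N$, $A$ and $k$, and we set
\[
T=\e^{-A},\qquad P=4A(k+2),\qquad R=3P .
\]
Constants never depend on $\e$ or on the cut-off $N$.

We use variables $z=(z_j)_{1\le|j|\le N}$ with the norm $|z|=\max|z_j|$, and call $z$ real if $z_{-j}=\bar z_j$. Put $\omega_{-j}=-\omega_j$ and $e_{-j}=e_j$. For a multi-index $\beta$, let $\ell(\beta)=(\beta_j-\beta_{-j})_{j\ge1}$ and $\bar\beta_j=\beta_{-j}$, and let $\langle\beta\rangle$ be the largest $|j|$ with $\beta_j\ne0$. The monomials $z^\beta$ with $\ell(\beta)=0$ are the products of the actions $z_jz_{-j}$.

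\begin{pro}\label{NF}
There is $C_0$ such that for every $N$ there are polynomials
\[
\cY=\sum_jz_je_j+\sum_{2\le|\beta|\le R}y_\beta z^\beta,\qquad
\Omega_j=\omega_j+\sum_{\substack{2\le|\beta|<R\\ \ell(\beta)=0}}\Omega_{j,\beta}z^\beta,\qquad
\varrho=1+\sum_{1\le|\beta|\le R}\varrho_\beta z^\beta
\]
with the following properties.

(i) The $y_\beta=y_{\bar\beta}$ are real smooth even functions on $\T$, the $\Omega_{j,\beta}=-\Omega_{-j,\beta}$ are real, and the $\varrho_\beta=\overline{\varrho_{\bar\beta}}$ are smooth functions on $\T$.

(ii) With $\cD=\sum_ji\Omega_jz_j\partial_{z_j}$, the functions
\[
\cE(z)=\cD^2\cY+F(\cY),\qquad \cE'(z)=\cD\varrho-\partial_x\big(c(\cY)\varrho\big)
\]
vanish to order $R+1$ at $z=0$.

(iii) For every $n$, $\|y_\beta\|_n\le C_nN^{C_0}\langle\beta\rangle^n$. Also $|\Omega_{j,\beta}|+\|\varrho_\beta\|_{C^3}\le CN^{C_0}$.
\end{pro}

\begin{proof}
The derivation $\cD$ kills the actions, so $\cD^2z^\beta=-(\beta\cdot\Omega)^2z^\beta$. We proceed by induction on $|\beta|$. The coefficient of $z^\beta$ in $\cE$ vanishes if
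\begin{equation}\label{hom}
\big(\cL-(\beta\cdot\omega)^2\big)y_\beta-2\omega_j\Omega_{j,\beta-1_j}e_j=\Phi_\beta .
\end{equation}
Here $1_j$ is the unit multi-index, and the second term is present only when $\ell(\beta-1_j)=0$, which happens for at most one $j$. The function $\Phi_\beta$ is a sum of a bounded number of terms already constructed. These are of the form $F_l(y_{\beta_1},\dots,y_{\beta_l})$ with $\sum\beta_i=\beta$, or $y_{\beta'}$ with $\beta'<\beta$ times two coefficients of the $\Omega$'s, where $y_{1_j}=e_j$. By induction $\Phi_\beta=\Phi_{\bar\beta}$ is real.

If the second term is present, we choose $\Omega_{j,\beta-1_j}$ so as to solve the $e_j$ component of (\ref{hom}), and we take $y_\beta\perp e_j$. On every other eigenfunction $e_i$, $i\ge1$, we divide by $\omega_i^2-(\beta\cdot\omega)^2$. This number has modulus at least $N^{-\tau}/C$. That is clear when $i>CN$, and it follows from (\ref{NR}) at order $R+1$ otherwise. The symmetries in (i) are preserved. The division costs a factor $CN^\tau$ in every $H^n$. By (\ref{tame}), the bound for $y_\beta$ in (iii) therefore propagates, with a power of $N$ which depends on $|\beta|$ but not on $n$.

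The coefficient of $z^\beta$ in $\cE'$ vanishes if
\[
(i\beta\cdot\omega-\partial_x)\varrho_\beta=\partial_x\mathsf a_\beta+\mathsf b_\beta .
\]
Here $\mathsf a_\beta$ is the coefficient of $z^\beta$ in $(c(\cY)-1)\varrho$, and $\mathsf b_\beta$ is that in $-\sum_ji(\Omega_j-\omega_j)z_j\partial_{z_j}\varrho$. Both involve only lower order coefficients of $\varrho$. If $\ell(\beta)\ne0$, we solve by Fourier series on $\T$, the divisors $\beta\cdot\omega-2n$ being controlled by (\ref{NR}). If $\ell(\beta)=0$, only monomials with $\ell(\beta')=0$ can contribute to $\mathsf b_\beta$, and for these $\beta'\cdot\Omega=\beta'\cdot\omega=0$. So $\mathsf b_\beta=0$, and we take $\varrho_\beta=-\mathsf a_\beta$. Each of the $R$ steps loses a fixed number of derivatives and a fixed power of $N$. This gives (iii) after enlarging $C_0$.
\end{proof}

We now choose the cut-off and the regularity of the data:
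\begin{equation}\label{cut}
N=\lfloor\e^{-\theta}\rfloor,\qquad \theta=\frac1{8(C_0+R+k+6)},\qquad m\ge k+4+\frac{2P}\theta .
\end{equation}
Let $\cW=(\cY,\cD\cY)$, and let $\cW_1(z)=\sum_jz_j(e_j,i\omega_je_j)$ be its linear part. Let $\Pi$ be the projector on the first $N$ modes, and $\Pi^\perp=1-\Pi$. For real $z(0)$ the flow of $\cD$ is $z_j(t)=e^{i\Omega_j(z(0))t}z_j(0)$, with real frequencies. We write
\[
y_a(t)=\cY(z(t)),\qquad \cA(t)=F'(y_a(t)),\qquad E(t)=\cE(z(t))=\partial_t^2y_a+F(y_a).
\]

\begin{lem}\label{app}
Let $\|U_0\|_{X^m}\le\e$ with $\e$ small. There is a real $z(0)$ with $|z(0)|\le C\e$ such that the following holds for all $t\in\R$.

(a) $|y_a|_{k+2}\le C\e$ and $\|(\cW-\cW_1)(z(t))\|_{X^{k+2}}\le C\e^{3/2}$.

(b) The quantities $\|U_0-\cW(z(0))\|_{X^{k+1}}$, $|E|_k$, $\|D\cE(z(t))\|_{\mathbb C^{2N}\to H^0}$ and $\|\cE'(z(t))\|_{C^0}$ are $O(\e^{2P})$.

(c) The following functions and their first $m$ time derivatives are $O(\e^{1/2})$: $\cA(t)-\cL$ as an operator $H^2\to H^0$, $D\cW(z(t))-\cW_1$ as an operator $\mathbb C^{2N}\to X^1$, $\varrho(z(t))-1$ in $C^3$, and $D\Omega_j(z(t))$.
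\end{lem}

\begin{proof}
Put $[z]_m=\max|j|^m|z_j|$. Then $[z]_m\le C\|\cW_1(z)\|_{X^m}$ and $\langle\beta\rangle^m|z^\beta|\le[z]_m^{|\beta|}$. There are $O(N^R)$ multi-indices. By (iii) and (\ref{cut}), on a ball $[z]_m\le C\e$, the map $\cW-\cW_1$ is Lipschitz with values in $X^m$, with constant $O(\e^{7/8})$. The contraction principle gives a real $z(0)$ in such a ball with $\Pi\cW(z(0))=\Pi U_0$. Then
\[
U_0-\cW(z(0))=\Pi^\perp\big(U_0-(\cW-\cW_1)(z(0))\big)
\]
has $X^{k+1}$ norm at most $CN^{k+1-m}\e\le C\e^{2P}$.

Consider the polydisc $|z|\le\e^{1/4}$. By (\ref{cut}), on this set $\Omega_j-\omega_j$ is $O(\e^{1/8})$. The same bound holds for $\cY$, $\cD\cY$, $\cD^2\cY$ in $H^{k+3}$, and for $\varrho-1$, $\cD\varrho$ in $C^3$. So $\cE$, $\cE'$ and $F'(\cY)$ are holomorphic and bounded there, with values in $H^{k+1}$, in $C^0$, and in the operators $H^2\to H^0$ respectively. Also $|\partial_t^nz(t)|\le C\e$ for $n\le m$, because $[z(0)]_m\le C\e$.

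Let $\Upsilon$ be a bounded holomorphic function on the polydisc, with values in a Banach space, which vanishes to order $l\geq 1$ at $0$. Rescale $z$ by $\e^{1/4}$ and apply Cauchy's inequalities, whose constants do not depend on the dimension. For $n\le m$ we get
\[
\|\partial_t^n\Upsilon(z(t))\|\le C\e^{3l/4},\qquad \|\partial_t^nD\Upsilon(z(t))\|\le C\e^{(3l-4)/4}.
\]
We use this with $l=1$, $l=2$ and $l=R+1$. The linear part of $y_a$ is estimated directly from $|z_j|\le C\e|j|^{-m}$. This proves all the statements.
\end{proof}

Let $y$ be the solution of (\ref{eq}) with data $U_0$, and put $V=y-y_a$ and $U=(V,V_t)$. By Lemmas \ref{equiv} and \ref{app}, $|V(0)|_{k+1}\le C\e^{2P}$. In the next two subsections we assume that, for some $T_*\in(0,T]$, the solution exists on $[-T_*,T_*]$ and satisfies
\begin{equation}\label{boot}
|V(t)|_{k+1}\le\e^P\qquad\text{for }|t|\le T_* .
\end{equation}
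Taylor's formula then gives
\begin{equation}\label{V}
V_{tt}+\cA(t)V=\mathsf f,\qquad \|\mathsf f\|_0+\|\mathsf f_t\|_0\le C\e^{2P}.
\end{equation}
Using the energy $\|V_t\|_0^2+\langle\cA V,V\rangle$, we deduce
\begin{equation}\label{short}
\|U(t)\|_{X^1}\le C\|U(t')\|_{X^1}+C\e^{2P}\qquad\text{when }|t-t'|\le3 .
\end{equation}

\subsection{The action of the remainder}

The goal of this subsection is to improve (\ref{boot}) in the energy norm.

\begin{pro}\label{low}
Under (\ref{boot}), $\|U(t)\|_{X^1}\le CT\e^{5P/4}$ for $|t|\le T_*$.
\end{pro}

We first show that $V$ has almost no component at low time frequency.

\begin{lem}\label{weak}
If $\psi\in C^{m-1}(\R,H^0)$ is supported in a subinterval of $[-T_*,T_*]$ of length at most $4$, then
\[
\Big|\int\langle V,\psi\rangle dt\Big|\le CT^3\e^{2P}\|\psi\|_{C^{m-1}(\R,H^0)} .
\]
\end{lem}

\begin{proof}
Let $\mathbb L(t)(v,v')=(v',-\cA(t)v)$ and $\sigma((v,v'),(u,u'))=\langle v,u'\rangle-\langle v',u\rangle$. Since $\cA$ is symmetric, $\mathbb L$ is skew for $\sigma$. By (\ref{V}), $U_t=\mathbb LU+(0,\mathsf f)$.

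Let $\xi(t)$ solve the linearization of the flow of $\cD$ along $z(t)$. The explicit form of the flow and Lemma \ref{app}(c) give $|\xi(t)|\le C(1+|t-t_1|)|\xi(t_1)|$. Differentiating the identity $\cD\cW=(\cD\cY,\cE-F(\cY))$ in $z$, we see that $Y=D\cW(z(t))\xi(t)$ satisfies
\[
Y_t=\mathbb LY+(0,D\cE(z(t))\xi),\qquad \|Y\|_{X^1}\le CN^2|\xi|\le CT|\xi| .
\]
Hence $\frac d{dt}\sigma(U,Y)=-\langle\mathsf f,Y^{(1)}\rangle+\langle V,D\cE\,\xi\rangle$, where $Y^{(1)}$ is the first component of $Y$. We integrate from $0$ to $t_1$ and use Lemma \ref{app}(b). Since $\xi(t_1)$ is arbitrary,
\begin{equation}\label{orth}
|\sigma(U(t),D\cW(z(t))\xi)|\le CT^3\e^{2P}|\xi|\qquad\text{for all }\xi\in\mathbb C^{2N},\ |t|\le T_* .
\end{equation}

Now consider the map
\[
\mathcal T(t):\Pi^\perp X^2\times\mathbb C^{2N}\to X^1,\qquad (Y,\xi)\mapsto\mathbb L(t)Y+D\cW(z(t))\xi ,
\]
where $\xi$ carries the norm $\|\cW_1(\xi)\|_{X^1}\ge|\xi|/C$. With $\cL$ and $\cW_1$ in place of $\cA$ and $D\cW$, this map is an isomorphism with uniform bounds. By Lemma \ref{app}(c), $\mathcal T(t)^{-1}$ exists and has $m$ bounded time derivatives.

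Let $M_n$ be the supremum of $|\int\sigma(U,Y_0)dt|$ over all $Y_0$ supported in the given interval with $\|Y_0\|_{C^n(\R,X^1)}\le1$. By (\ref{boot}), $M_0\le C\e^P$. For $1\le n\le m-1$, write $Y_0=\mathcal T(Y,\xi)$. Then $Y$ has the same time support as $Y_0$. As it contains only modes above $N$, we have $\|Y\|_{C^n(\R,X^1)}\le C/N$. By (\ref{orth}) and an integration by parts,
\[
\int\sigma(U,Y_0)dt=-\int\sigma(\mathbb LU,Y)dt+O(T^3\e^{2P})=\int\sigma(U,Y_t)dt+O(T^3\e^{2P}).
\]
So $M_n\le CN^{-1}M_{n-1}+CT^3\e^{2P}$. Since $N^{1-m}\le C\e^P$, we get $M_{m-1}\le CT^3\e^{2P}$. It remains to take $Y_0=(0,\psi)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{low}]
If $T_*\le3$, the result follows from (\ref{short}). Assume $T_*>3$. Let $\chi\in C_0^\infty(-1,1)$ be real, even and equal to $1$ near $0$. Let $\cH$ be the convolution in time with $\mathrm{p.v.}\,\chi(t)/(\pi t)$. Its symbol is bounded, and equals $-i\operatorname{sign}\tau+O(|\tau|^{-\infty})$ at infinity. For $|t|\le T_*-1$ define
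\[
Z=V+i\cH V,\qquad Q(t)=\operatorname{Im}\langle Z_t,\bar Z\rangle .
\]
The quantity $Q$ plays the role of the total action of the high modes.

\emph{Almost conservation of $Q$.} We have $\|\cH v\|\le C\sup(\|v\|+\|v_t\|)$ in any norm, the supremum being over $[t-1,t+1]$. So $\|Z\|_2+\|Z_t\|_0\le C\e^P$. By (\ref{short}), $\|Z(0)\|_0\le C\e^{2P}$, whence $|Q(0)|\le C\e^{3P}$. From (\ref{V}) and the symmetry of $\cA$,
\[
Q'=\operatorname{Im}\big\langle\mathsf f+i\cH\mathsf f+i[\cA,\cH]V,\bar Z\big\rangle .
\]
The terms containing $\mathsf f$ are $O(\e^{3P})$. Using the symmetry again,
\[
\langle[\cA,\cH]V,\bar Z\rangle(t)=\int\langle V(t'),\psi(t')\rangle dt',\qquad
\psi(t')=\chi(t-t')\frac{\cA(t)-\cA(t')}{\pi(t-t')}\bar Z(t).
\]
By Lemma \ref{app}(c), $\|\psi\|_{C^{m-1}(\R,H^0)}\le C\|Z(t)\|_2\le C\e^P$. Lemma \ref{weak} gives $|Q'|\le CT^3\e^{3P}$. Hence $|Q|\le CT^4\e^{3P}$.

\emph{Coercivity of $Q$.} Let $|t_0|\le T_*-2$. Let $\vartheta$ be the translate by $t_0$ of a fixed real function in $C_0^\infty(-1,1)$ which equals $1$ on $[-\frac12,\frac12]$. By Plancherel's formula,
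\[
\int\vartheta^2Q\,dt=\frac1{2\pi}\int\tau\|\widehat{\vartheta Z}(\tau)\|_0^2\,d\tau
\ge\int\|\vartheta Z\|_0^2\,dt-\frac1{2\pi}\int_{\tau\le1}(1-\tau)\|\widehat{\vartheta Z}(\tau)\|_0^2\,d\tau .
\]
We have $\widehat{\vartheta Z}(\tau)=\int\psi_\tau V\,dt$, where $\psi_\tau=(1-i\cH)(\vartheta e^{-i\tau t})$ is supported in $[t_0-2,t_0+2]$. The symbol of $1-i\cH$ decays rapidly at $+\infty$, and the Fourier transform of $\vartheta e^{-i\tau t}$ decays rapidly away from $-\tau$. Therefore $\|\psi_\tau\|_{C^{m-1}}\le C(1+|\tau|)^{-2}$ for $\tau\le1$. By Lemma \ref{weak}, the last integral above is $O(T^6\e^{4P})$. As $V=\operatorname{Re}Z$ and $T^2\le\e^{-P}$, we obtain
\[
\int\|\vartheta V\|_0^2\,dt\le CT^4\e^{3P}.
\]

On $[t_0-\frac12,t_0+\frac12]\times\Sp$, the function $V$ is thus $O(T^2\e^{3P/2})$ in $L^2$. By (\ref{boot}) it is $O(\e^P)$ in the space-time $H^2$ norm. By interpolation it is $O(T\e^{5P/4})$ in the space-time $H^1$ norm. So $\|U(t_1)\|_{X^1}\le CT\e^{5P/4}$ at some time $t_1$ with $|t_1-t_0|\le\frac12$. Since $t_0$ is arbitrary, (\ref{short}) concludes the proof.
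\end{proof}

\subsection{Energy control and proof of main theorem}

The plain Sobolev energy could grow like $e^{C\e t}$, through the compression of sound rays. We correct it with the density $\varrho=\varrho(z(t))$, so that only polynomial growth remains.

\begin{pro}\label{high}
Under (\ref{boot}), with suprema taken over $|t|\le T_*$,
\[
\sup|V|_{k+1}\le CT\e^{2P}+CT^k\sup\|U\|_{X^1}.
\]
\end{pro}

\begin{proof}
Let $W=\partial_t^kV$, $c=c(y)$ and $\eta=|V|_k+\e^{2P}$. By Sobolev's embedding, $c-1$ is $O(\e)$ in $C^3$ as a function of $(t,x)$.

\emph{The equation for $W$.} Apply Lemma \ref{faa} with $n=k$ to $y$ and to $y_a$, and subtract. Since $|y_a|_{k+2}\le C\e$, we get in $H^0$
\[
W_{tt}+F'(y)W+k\big(\partial_tF'(y)\big)\partial_t^{k-1}V=O(\eta).
\]
The same lemma with $n=k-1$ gives $W_t+F'(y)\partial_t^{k-1}V=O(\eta)$. By (\ref{lin}),
\[
\big(\partial_tF'(y)\big)v=\frac{2c_t}{c}F'(y)v+O(\|v\|_1).
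\]
Combining these, and writing $h=w'/w$, we find
\begin{equation}\label{W}
W_{tt}-\partial_x(c^2W_x)-hc^2W_x-2k\frac{c_t}cW_t=G,\qquad \|G\|_0\le C\eta .
\end{equation}

\emph{The corrected energy.} We view $W$ as an even function on $\T$, and all integrals are now over $\T$. Set
\[
S=W_t+cW_x,\qquad \tilde S=W_t-cW_x,\qquad \mathrm D=\partial_t-c\partial_x .
\]
Then (\ref{W}) reads
\[
2\,\mathrm DS=\Big(\frac{c_t}c+c_x+hc\Big)(S-\tilde S)+2k\frac{c_t}c(S+\tilde S)+2G .
\]
Let $\varphi=(c\varrho)^{-2k-1}$. Multiply by $\varphi Sw$ and integrate by parts. There are no boundary terms, since $w$ vanishes at $0$ and $\pi/2$. The terms in $hS^2$ cancel, and we obtain
\begin{equation}\label{id1}
\frac d{dt}\int\varphi S^2w=\int\Big(\mathrm D\varphi+(2k+1)\frac{c_t}c\varphi\Big)S^2w+\int a\,S\tilde S\,w+2\int\varphi SG\,w .
\end{equation}
Here we used that $S\tilde S=W_t^2-c^2W_x^2$ is even, and $a$ denotes the even part of
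\[
\varphi\Big((2k-1)\frac{c_t}c-c_x-hc\Big).
\]
The function $h$ is odd with simple poles at $0$ and $\pi/2$. It enters $a$ only multiplied by the odd part of $\varphi$, which vanishes at these points. So $a$ is bounded in $C^1$ in $(t,x)$. By (\ref{W}) again,
\begin{equation}\label{id2}
\frac d{dt}\int aWW_t\,w=\int a\,S\tilde S\,w+\int W\Big(a_tW_t-c^2a_xW_x+2ka\frac{c_t}cW_t+aG\Big)w .
\end{equation}
Identities (\ref{id1}) and (\ref{id2}) have bounded coefficients. They hold for our finite energy solution of the linear equation (\ref{W}), by approximation of its data and source.

The weight was chosen so that
\[
\mathrm D\varphi+(2k+1)\frac{c_t}c\varphi=-(2k+1)\frac\varphi\varrho\big(\varrho_t-\partial_x(c\varrho)\big),
\]
and
\[
\varrho_t-\partial_x(c\varrho)=\cE'(z(t))-\partial_x\big((c(y)-c(y_a))\varrho\big)=O(\e^P)
\]
by Lemma \ref{app}(b) and (\ref{boot}). Subtracting (\ref{id2}) from (\ref{id1}), and using $\|W\|_0\le\eta$, we get
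\[
\Big|\frac d{dt}\int(\varphi S^2-aWW_t)\,w\Big|\le C\e^P|V|_{k+1}^2+C\eta\,|V|_{k+1}.
\]

\emph{Conclusion.} Let $\mathsf X=\sup|V|_{k+1}$ and $\mathsf Y=\sup\eta$. We have $\int S^2w=\int(W_t^2+c^2W_x^2)w$ and $\varphi\ge\frac12$. So Lemma \ref{equiv} gives
\[
|V|_{k+1}^2\le C\int(\varphi S^2-aWW_t)\,w+C\eta^2 .
\]
Integrating in time and using $|V(0)|_{k+1}\le C\e^{2P}$, we find
\[
\mathsf X^2\le CT\e^P\mathsf X^2+CT\mathsf X\mathsf Y+C\mathsf Y^2 .
\]
Since $T\e^P$ is small, $\mathsf X\le CT\mathsf Y$. On the other hand, Lemma \ref{equiv} with $n=k$ and interpolation between $X^1$ and $X^{k+1}$ give
\[
\mathsf Y\le C\mathsf X^{1-1/k}\big(\sup\|U\|_{X^1}\big)^{1/k}+C\e^{2P}.
\]
Young's inequality ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\mathcal N$ from Theorem \ref{small} and $m$ as in (\ref{cut}). By Proposition \ref{local} and the bound $|V(0)|_{k+1}\le C\e^{2P}$, inequality (\ref{boot}) holds for some $T_*>0$. Whenever it holds with $T_*\le T$, Propositions \ref{low} and \ref{high} and the choice $P=4A(k+2)$ give
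\[
\sup_{|t|\le T_*}|V|_{k+1}\le CT^{k+1}\e^{5P/4}=C\e^{P+A}\le\tfrac12\e^P
\]
for small $\e$. Moreover $|y|_{k+1}\le C\e$ on $[-T_*,T_*]$, so Proposition \ref{local} continues the solution beyond $\pm T_*$. By continuity, (\ref{boot}) holds with $T_*=T=\e^{-A}$.

This proves existence, the bound $C\e$, and the approximation by the quasi-periodic function $\cW(z(t))$. Uniqueness follows from Proposition \ref{local}. Finally, Lemma \ref{app}(a) gives $(y,y_t)=\cW_1(z(t))+O(\e^{3/2})$ in $X^1$. The function $\cW_1(z(t))$ has norm $O(\e)$, and its mode energies $4\omega_j^2|z_j|^2$ are constant. The Cauchy--Schwarz inequality then gives $\sum_j|I_j(t)-I_j(0)|\le C\e^{5/2}$.
\end{proof}

\end{document}
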